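\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Aa}{{\mathcal A}}
\newcommand{\Bb}{{\mathcal B}}
\newcommand{\Dd}{{\mathcal D}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\h}{{\mathfrak h}}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\p}{\partial}
\newcommand{\ii}{\sqrt{-1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\vol}{vol}
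\DeclareMathOperator{\spt}{spt}

\begin{document}

\title[Volume minimizing subgroups]{Volume minimizing subgroups in special
unitary and orthogonal groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The standard subgroups $SU(m)\subset SU(n)$ and $SO(m)\subset SO(n)$ are
totally geodesic and represent nonzero homology classes. We prove that there is
an absolute constant $m_0$ such that they minimize volume in these classes for
all $m\ge m_0$ and all $n>m$. The subgroup $SU(m)$ is calibrated by the product
of the primitive bi-invariant forms of degrees $3,5,\dots,2m-1$. The subgroup
$SO(m)$ minimizes volume modulo $2$, and it is calibrated if $m$ is odd. In each
case the only minimizing cycles are translates of the subgroup. These results
follow from a sharp inequality for the expected determinant of a Gaussian
compression of matrices. We prove it by comparing the second variations of the
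calibration and of the volume at a plane which maximizes a penalized quotient of
the two.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The study of volume minimizing cycles in compact Lie groups goes back to the
1970s, see \cite{Thi1978}. Every real cohomology class of such a group has a
bi-invariant representative, so these groups are natural spaces for the theory
of calibrations of Harvey and Lawson. Let us recall its basic notion.

\begin{definition}(\cite{HL1982}) The {\it comass} of an $N$-form on a
Riemannian manifold is the supremum of its values on orthonormal $N$-tuples of
tangent vectors. A closed form of comass one is a {\it calibration}. An oriented
submanifold is {\it calibrated} by it if the form restricts to the volume form.
\end{definition}

A closed calibrated submanifold has least volume in its real homology class. The
difficulty lies in computing the comass, which is a maximum over a Grassmannian
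of large dimension.

Let $G_n$ be $SU(n)$ or $SO(n)$ with a bi-invariant metric, and let
$G_m\subset G_n$ be the subgroup fixing the last $n-m$ basis vectors. These
subgroups are the most elementary cycles in $G_n$, and we ask whether they
minimize volume in their homology classes.

\begin{remark} 1. Tasaki \cite{Tasaki1985} proved that $SU(2)\subset SU(n)$ is
calibrated by the Cartan 3-form. Uniqueness in this case is treated in
\cite{OT1986}.

2. Stability of subgroups was studied in \cite{Le1990} and \cite{MT1990}. In
particular, simple subgroups of Dynkin index one, such as $SU(m)\subset SU(n)$,
are stable \cite{MT1990}. Stability gives no information on distant competitors.

3. Liu \cite{Liu1995} studied the invariant forms obtained by averaging volume
forms of spheres. By Hodge duality they are related to the case $n=m+1$. Critical
planes of invariant forms are discussed in \cite{Robles2012} and
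\cite{Hitchin2022}.

4. For Grassmannians, volume minimizing sub-Grassmannians were found by Gluck,
Morgan and Ziller \cite{GMZ1989} using calibrations, and by L\^e \cite{Le1993}
using integral geometry. L\^e's method also works with coefficients in $\Z_2$.
\end{remark}

To our knowledge, there is no $m\ge3$ for which $SU(m)$ has been known to
minimize volume in every $SU(n)$. In this paper we answer the question, in both
series and {\it for all $n$}, for all but finitely many $m$. More precisely,
there is an absolute constant $m_0$ such that the following holds whenever
$n>m\ge m_0$ (Theorems \ref{thm:min}, \ref{thm:unique}).
\begin{itemize}
\item $SU(m)\subset SU(n)$ is calibrated by a constant multiple of
\[
\tr(g^{-1}dg)^3\wedge\tr(g^{-1}dg)^5\wedge\dots\wedge\tr(g^{-1}dg)^{2m-1}.
\]
\item $SO(m)\subset SO(n)$ has least volume in its $\Z_2$-homology class. If $m$
is odd, it is calibrated by a bi-invariant form.
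\item Every minimizing cycle is a two-sided translate of the subgroup.
\end{itemize}
We have not computed $m_0$, and our argument does not decide the cases
$3\le m<m_0$ of the unitary problem. In the orthogonal series some restriction on
$m$ is necessary for the statement on calibrations (Section \ref{sec:ex}).

All these statements follow from one pointwise inequality (Theorem
\ref{thm:main}), whose proof is variational. We sum second variations over a
family of linear deformations, an idea which is due to Lawson and Simons
\cite{LS1973} in the setting of stable currents. For the calibration this sum is
given by an identity of Hua type (Proposition \ref{prop:hua}). By itself the
resulting test does not single out the Lie algebra of $G_m$ (Remark
\ref{rem:need}). We therefore multiply the function to be maximized by a factor
measuring the failure of a plane to be a subalgebra. This factor forces a
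maximizing plane to consist of matrices of size $O(m)$. An averaging formula
which lowers the size by one then forces the size to be exactly $m$.

Our paper is organized as follows. In Section \ref{sec:dens} we introduce the
invariant densities and derive two identities for them. Section \ref{sec:var}
contains the second variation estimates, and Section \ref{sec:ineq} the proof of
the pointwise inequality. In Section \ref{sec:cycles} we pass to cycles, and in
Section \ref{sec:ex} we give examples. Three elementary facts are collected in
the Appendix. Throughout, $C$ and $O(\cdot)$ denote constants and bounds which
are independent of $m$ and $n$.

\section{Invariant densities on $\mathfrak{su}(n)$ and $\mathfrak{so}(n)$}
\label{sec:dens}

In this section we define an invariant function $h$ on planes by means of
Gaussian matrices (Definition \ref{def:h}), and identify it in the unitary case
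(Lemma \ref{lem:prod}). Then we prove an averaging formula and a second order
identity for $h$ (Propositions \ref{prop:avg}, \ref{prop:hua}).

\subsection{Gaussian compressions}

Put $\F=\C$, $d=2$ in the unitary case, and $\F=\R$, $d=1$ in the orthogonal
case. Let $\h_n$ be the space of Hermitian $n\times n$ matrices with inner
product $\tr XY$. Let $\g_n\subset\h_n$ consist of the traceless matrices if
$d=2$, and of the purely imaginary matrices if $d=1$. Thus $\ii\,\g_n$ is the Lie
algebra of $G_n$. We write $|W|$ for the Hilbert--Schmidt norm and $\|W\|$ for
the operator norm. Hermitian products are antilinear in the first argument.

Fix $m\ge 2$ and put $N=\dim\g_m$. A {\it plane} is an $N$-dimensional subspace
of $\g_n$. For a subspace $V\subset\F^n$ let $\g(V)$ be the space of $X\in\g_n$
which vanish on $V^\perp$. The planes $\g(V)$ with $\dim V=m$ are called
{\it standard}.

Let $\Det$ be the volume form of $\h_m$ if $d=2$, and of $\g_m$ if $d=1$. For an
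$m\times m$ matrix $g$ over $\F$, the map $Y\mapsto g^*Yg$ multiplies $\Det$ by
$|\det g|^{2m}$, respectively by $(\det g)^{m-1}$. Put $k=m$, respectively
$k=(m-1)/2$. Let $A$ be an $n\times m$ matrix with independent standard
$\F$-valued Gaussian entries, and set $Z_n=\E\det(A^*A)^k$.

\begin{definition}\label{def:h} If $d=1$, we put for $X_1,\dots,X_N\in\g_n$
\[
h(X_1,\dots,X_N)=Z_m^{-1}\,\E\,\big|\Det(A^*X_1A,\dots,A^*X_NA)\big|.
\]
If $d=2$, we put for $X_0,\dots,X_N\in\h_n$
\begin{align*}
\Om(X_0,\dots,X_N)&=Z_m^{-1}\,\E\Det(A^*X_0A,\dots,A^*X_NA),\\
\om(X_1,\dots,X_N)&=\sqrt m\;\Om(ee^*,X_1,\dots,X_N),\qquad h=|\om|,
\end{align*}
where $e$ is the last basis vector of $\C^{n+1}$. For a plane $\xi$ we denote by
$h(\xi)$ the value of $h$ on an orthonormal basis of $\xi$.
\end{definition}

These functions are invariant under conjugation by $U(n)$, respectively $O(n)$,
and are compatible with the inclusions $\h_n\subset\h_{n+1}$. Let $\theta$ be the
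tautological matrix valued 1-form on $\h_n$, and let $\psi_j=\tr\theta^j$. The
form $\psi_j$ vanishes for even $j$.

\begin{lemma}\label{lem:prod} Let $d=2$. Then $\om$ is a multiple of
$\psi_3\wedge\psi_5\wedge\dots\wedge\psi_{2m-1}$ by a constant independent of
$n$, and $\Om=m^{-1/2}\,\psi_1\wedge\om$.
\end{lemma}

\begin{proof} By Wick's formula, $\Om$ is a linear combination of monomials
$\psi_{j_1}\wedge\dots\wedge\psi_{j_l}$ with coefficients independent of $n$.
Here the $j_i$ are distinct odd numbers with sum $m^2$. Either $l<m$, or they are
$1,3,\dots,2m-1$.

Suppose that $l<m$. For each $j_i=2t+1$ take a separate diagonal block of size
$t+1$, and in it the $2t+1$ matrices
\[
E_{00},\qquad E_{0a}+E_{a0},\qquad \ii\,(E_{0a}-E_{a0}),\qquad 1\le a\le t.
\]
If a product of an odd number of these matrices has nonzero trace, then its
factors come from one block and include the matrix $E_{00}$ of that block. Hence
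all other monomials vanish on the resulting $m^2$-tuple. The given monomial does
not, since on the span of a block
$\psi_{2t+1}=(2t+1)\,\theta_{00}\wedge(\sum_a\theta_{0a}\wedge\theta_{a0})^t\ne0$.
On the other hand, for $X$ in this tuple the Hermitian forms $A^*XA$ all vanish
on the common kernel of $l$ rows of $A$. This kernel is nonzero, so the forms do
not span $\h_m$. Thus $\Om$ vanishes on the tuple, and the coefficient of the
monomial is zero.

So $\Om$ is a multiple of $\psi_1\wedge\psi_3\wedge\dots\wedge\psi_{2m-1}$. The
lemma follows, because $\psi_j(ee^*,\cdot)$ vanishes on $\h_n$ for $j\ge3$.
\end{proof}

For odd $j\ge3$ the contraction of $\psi_j$ with the identity matrix is
$j\psi_{j-1}=0$. Hence $\om$ is unchanged if we add scalar matrices to its
arguments. Since $|\Om|=1$ on an orthonormal basis of $\h_m$, we have in both
cases
\begin{equation}\label{eq:norm}
h(\xi)=1\quad\text{for every standard plane }\xi.
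\end{equation}

\subsection{Two identities}

For a unit vector $v\in\F^n$ let $\pi_v:\g_n\to\g(v^\perp)$ be the orthogonal
projection. Put
\[
I(y)=(1+y)\log(1+y)+(1-y)\log(1-y),\qquad 0\le y\le1.
\]

\begin{proposition}\label{prop:avg} Let $n>m$ and $\gamma_n=Z_n/Z_{n-1}$. If $v$
is uniformly distributed on the unit sphere of $\F^n$, then for $X_i\in\g_n$
\begin{equation}\label{eq:avg}
h(X_1,\dots,X_N)\le\gamma_n\,\E\,h(\pi_vX_1,\dots,\pi_vX_N).
\end{equation}
Moreover, $\log\gamma_n=\frac{dn}2I(m/n)+O(\log n)$.
\end{proposition}

\begin{proof} Write $A=B(A^*A)^{1/2}$. The isometry $B:\F^m\to\F^n$ is uniformly
distributed and independent of $A^*A$. So in Definition \ref{def:h} we may replace
$A$ by $B$, if we multiply by $Z_n$. We can choose $B$ by first choosing $v$, and
then a uniform isometry into $v^\perp$. For $d=1$ this gives (\ref{eq:avg}) with
equality. For $d=2$ it gives
\[
\Om(1,X_1,\dots,X_N)=\gamma_n\,\E\,\Om(P,PX_1P,\dots,PX_NP),\qquad P=1-vv^*.
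\]
As $PX_iP-\pi_vX_i$ is a multiple of $P$, Lemma \ref{lem:prod} turns this into
\[
n\,\om(X_1,\dots,X_N)=(n-1)\gamma_n\,\E\,\om(\pi_vX_1,\dots,\pi_vX_N),
\]
and (\ref{eq:avg}) follows. By the Gram--Schmidt process, $\det(A^*A)$ is the
product of the squared norms of independent Gaussian vectors in
$\F^n,\dots,\F^{n-m+1}$. Hence
\[
\gamma_n=\frac{\Gamma(\frac{dn}2+k)\,\Gamma(\frac{d(n-m)}2)}
{\Gamma(\frac{dn}2)\,\Gamma(\frac{d(n-m)}2+k)},
\]
and Stirling's formula gives the last assertion.
\end{proof}

Fix a unit vector $u\in\F^n$. For $z\in\F^n$ and small $s\in\R$ put
\[
H_z=uz^*+zu^*,\qquad p=1+sH_z,
\]
and for $X_1,\dots,X_N\in\g_n$ let
\begin{equation}\label{eq:var}
X_i(s)=\text{the traceless part of }p^{1/2}X_ip^{1/2}.
\end{equation}
Then $X_i(s)\in\g_n$. We write $h_z(s)=h(X_1(s),\dots,X_N(s))$. From now on
$\sum_z$ means summation over an orthonormal basis of $\F^n$ {\it as a real
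vector space}. For an expression quadratic in $z$ the choice of basis is
irrelevant.

\begin{proposition}\label{prop:hua} If $h(X_1,\dots,X_N)>0$, then $h_z$ is smooth
near $0$, and
\[
\sum_zh_z''(0)=-2(2-d)\,h_u'(0).
\]
\end{proposition}

\begin{proof} Let $f(A)$ be the function whose expectation defines $h$ (if $d=1$)
or $\Om$ (if $d=2$), for a fixed tuple of matrices. Replacing each matrix $X$ of
the tuple by $p^{1/2}Xp^{1/2}$ amounts to giving the columns of $A$ the covariance
$p$. The resulting function $F(p)$ is smooth. We may assume $u=e_1$. Put
\[
\p_{a\alpha}=\p/\p A_{a\alpha},\qquad
\Delta_{ab}=\sum_\alpha\p_{a\alpha}\bar\p_{b\alpha},\qquad
R_{\alpha\beta}=\sum_bA_{b\alpha}\p_{b\beta}.
\]
For $d=1$ we read $\bar\p=\p$ and take derivatives of $f$ as distributions. By the
heat equation, a derivative of $F$ in the direction $H$ corresponds to applying
$\frac d2\sum H_{ab}\Delta_{ab}$ to $f$. Gaussian integration by parts gives, at
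$p=1$,
\[
\sum_z\p^2_{H_z}F=d^2\,\E\sum_b\Delta_{1b}\Delta_{b1}f
=d^2\,\E\sum_{\alpha,\beta}R_{\alpha\beta}\,\p_{1\alpha}\bar\p_{1\beta}f.
\]
We have $[R_{\alpha\beta},\p_{1\gamma}]=-\delta_{\alpha\gamma}\p_{1\beta}$, and
$f(Ag)=|\det g|^{2k}f(A)$.

If $d=1$, then $R_{\alpha\beta}f=(m-1)\delta_{\alpha\beta}f$. So the last sum
equals $((m-1)-m-1)\Delta_{11}f$. Since $\E\Delta_{11}f=\p_{H_u}F$, this is our
claim.

If $d=2$, then $R_{\alpha\beta}f=m\delta_{\alpha\beta}f$, and $R_{\alpha\beta}$
commutes with $\bar\p_{1\gamma}$. So the sum equals $(m-m)\Delta_{11}f=0$. We apply
this in $\C^{n+1}$ to the tuple $(ee^*,X_1,\dots,X_N)$. For $z\in\C^n$ we have
$\sqrt m\,F(1+sH_z)=\pm h_z(s)$, with a fixed sign. For $z=e$ and $z=\ii\,e$ we have
\[
\tr(p\,ee^*)=1,\qquad \tr(pX_i)=\tr X_i=0,\qquad X_ipX_j=X_iX_j.
\]
By Lemma \ref{lem:prod}, $F(1+sH_z)$ is then constant in $s$. Hence these two
directions contribute nothing, and $\sum_zh_z''(0)=0$.
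\end{proof}

\begin{remark} Proposition \ref{prop:hua} is of the same type as Hua's equations
for Poisson integrals on the classical domains \cite{Hua1963}. For the role of
expected absolute determinants in integral geometry see \cite{BL2020}.
\end{remark}

\section{Second variation of the volume and of the bracket defect}\label{sec:var}

In this section we introduce the bracket defect of a plane (Definition
\ref{def:defect}). We estimate its first two variations, and those of the volume,
under the deformations (\ref{eq:var}) (Proposition \ref{prop:second}). All
estimates are independent of $n$.

\subsection{The bracket defect}

Let $\xi\subset\g_n$ be a subspace with orthonormal basis $(X_i)$. Put
\[
\Phi(Y)=\sum_iX_iYX_i,\qquad\rho=\Phi(1)=\sum_iX_i^2.
\]
Both are independent of the basis, and $\tr\rho=\dim\xi$. The map $\Phi$ is
self-adjoint and preserves positivity. For $\xi=\h_n$ the same formula gives
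$\Phi(Y)=\tr Y$. For $\xi=\g_n$ and $d=1$ it gives $\frac12(\tr Y-Y^T)$. Hence for
every $\xi$
\begin{equation}\label{eq:Phi}
0\le\Phi(Y)\le\tfrac d2\tr Y\quad\text{if }Y\ge0.
\end{equation}

\begin{definition}\label{def:defect} Let $c_{ijk}=\ii\,\tr([X_i,X_j]X_k)$. The
{\it bracket defect} of $\xi$ is
\[
\Dd(\xi)=\Aa(\xi)-\Bb(\xi),\qquad
\Aa=\sum_{i,j}|[X_i,X_j]|^2,\quad\Bb=\sum_{i,j,k}c_{ijk}^2.
\]
\end{definition}

Thus $\Dd$ is the sum of the squared distances of the matrices $\ii\,[X_i,X_j]$
from $\xi$. It vanishes on standard planes, and
\begin{equation}\label{eq:Dbound}
0\le\Dd\le\Aa\le4\tr\rho^2.
\end{equation}
Let $\Lambda\ge\|\rho\|$. For $X\in\h_n$ we have
$\sum_j|[X,X_j]|^2\le4\tr(X\rho X)\le4\Lambda|X|^2$. So the real symmetric matrices
\[
Q_{il}=-\sum_j\tr([X_i,X_j][X_l,X_j]),\qquad Q'_{il}=\sum_{j,k}c_{ijk}c_{ljk}
\]
satisfy
\begin{equation}\label{eq:Q}
0\le Q'\le Q\le4\Lambda.
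\end{equation}

Now let $\xi$ be a plane. For a unit vector $u\in\F^n$ we set
\[
\lambda=\la u,\rho u\ra,\qquad
\sigma=\la u,\Phi(\rho)u\ra=\sum_{i,j}|X_iX_ju|^2,\qquad r=|\rho u|^2.
\]
Note that $\sigma,r\le\Lambda\lambda$. By a {\it word} we mean a product of the
$X_i$ in which each index occurs at most twice, summed over the repeated indices.
The other indices are called {\it free}.

\begin{lemma}\label{lem:words}
\begin{enumerate}
\item For a word $W$ of length $\ell$, the sum of $|Wu|^2$ over the free indices
is at most $\Lambda^{\ell-1}\lambda$.
\item Let $W$ be a word of length four without free indices, or one of the
matrices $\sum Q_{il}X_iX_l$, $\sum Q'_{il}X_iX_l$, $\sum c_{ijk}X_iX_jX_k$. Then
\[
|Wu|^2+|W^*u|^2\le C\Lambda^3\lambda,\qquad|\la u,Wu\ra|\le C\Lambda\lambda.
\]
\item The number $\mu=\sum_{i,j}\la X_iX_ju,X_jX_iu\ra$ satisfies
$|\mu|\le\lambda$.
\end{enumerate}
\end{lemma}

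\begin{proof} The map $w\mapsto(X_iw)_i$ and its adjoint
$(w_i)_i\mapsto\sum X_iw_i$ have norm at most $\sqrt\Lambda$. Read a word from the
right. The first letter produces a family of vectors of norm $\sqrt\lambda$, and
each further letter applies one of these two maps to one index. This proves (1).

For a word of length four, (2) follows from (1) by splitting $\la u,Wu\ra$ in the
middle. In the other cases $W^*=\pm W$ and $Wu=\sum X_iw_i$, where
$\sum|w_i|^2\le C\Lambda^2\lambda$ by (\ref{eq:Q}). This gives both bounds.

For (3), write $\mu=\sum_j\la X_ju,\Phi(X_j)u\ra$. Complete $(X_j)$ to an
orthonormal basis $(Y)$ of $\h_n$. Since $\sum_YYWY=\tr W$, we get
\[
\sum_j|\Phi(X_j)u|^2\le\sum_Y|\Phi(Y)u|^2
=\sum_{i,l}\tr(X_iX_l)\la X_iu,X_lu\ra=\lambda.
\]
Now apply the Cauchy--Schwarz inequality.
\end{proof}

\subsection{The variation formulas}

With $X_i(s)$ as in (\ref{eq:var}), let $\xi_s$ be their span, and put
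\[
U_z(s)=|X_1(s)\wedge\dots\wedge X_N(s)|,\qquad\Dd_z(s)=\Dd(\xi_s).
\]
Primes denote derivatives at $s=0$.

\begin{proposition}\label{prop:second} We have
\begin{gather}
(\log U_u)'=2\lambda,\qquad\sum_z\big((\log U_z)'\big)^2=4r,\qquad
\sum_z(\log U_z)''\le-4\sigma+4\lambda,\label{eq:U}\\
|\Dd_u'|\le C\Lambda\lambda,\qquad\sum_z(\Dd_z')^2\le C\Lambda^3\lambda,
\label{eq:D1}\\
\sum_z\Dd_z''\ge8(N-1)\lambda
-C\big(\Lambda\sigma+\Lambda\lambda+\sqrt{\Lambda^3\lambda\sigma}\,\big).
\label{eq:D2}
\end{gather}
\end{proposition}

\begin{proof} Write $H=H_z$. For arbitrary complex matrices $W,W_1,W_2$, direct
expansion gives
\begin{gather}
\sum_z|\tr HW|^2\le4(|Wu|^2+|W^*u|^2),\label{eq:rule1}\\
\begin{split}
\sum_z\tr(HW_1HW_2)&=d\,\big(\tr W_1\,\la u,W_2u\ra+\tr W_2\,\la u,W_1u\ra\big)\\
&\quad+(2-d)\,\la u,(W_1^TW_2+W_1W_2^T)u\ra.
\end{split}\label{eq:rule2}
\end{gather}
If $W$ is Hermitian with entries in $\F$, then the left side of (\ref{eq:rule1})
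equals $4|Wu|^2$. The last term of (\ref{eq:rule2}) occurs only for $d=1$, and in
that case $X_i^T=-X_i$.

{\it The volume.} The Gram matrix of the $X_i(s)$ is $G=1+sa+s^2b$, where
\[
a_{ij}=\tr H(X_iX_j+X_jX_i),\qquad
b_{ij}=\tr(HX_iHX_j)-\tfrac1n\tr(HX_i)\tr(HX_j).
\]
We obtain
\begin{equation}\label{eq:a}
\sum_z|a|^2=8\sigma+8\mu\le16\sigma.
\end{equation}
If $d=1$, then $\sum_zb_{ij}=-2\la X_iu,X_ju\ra$. If $d=2$, only the second term
of $b_{ij}$ survives the summation. In both cases
\begin{equation}\label{eq:b}
\sum_zb\le0,\qquad\tr\sum_zb\ge-4\lambda.
\end{equation}
Since $U_z^2=\det G$, we have $(\log U_z)'=\tr\rho H$ and
$(\log U_z)''=\tr b-\frac12|a|^2$. Now (\ref{eq:U}) follows from (\ref{eq:a}),
(\ref{eq:b}) and Lemma \ref{lem:words}(3).

{\it The term $\Aa$.} The inverse of $G$ is
$(G^{ij})=1-sa+s^2(a^2-b)+O(s^3)$. Scalar matrices do not affect commutators.
Hence
\[
\Aa(\xi_s)=\sum G^{ik}G^{jl}\,\Gamma_{ijkl},\qquad
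\Gamma_{ijkl}=-\tr([pX_i,pX_j][pX_k,pX_l]).
\]
Write $\Gamma=\Gamma^0+s\Gamma^1+s^2\Gamma^2+\cdots$. The coefficients of $s$ and
$s^2$ in $\Aa(\xi_s)$ are
\begin{align*}
\Aa_1&=\sum\Gamma^1_{ijij}-2\tr(aQ),\\
\Aa_2&=\sum\Gamma^2_{ijij}-2\sum a_{ik}\Gamma^1_{ijkj}
+2\tr((a^2-b)Q)+\sum a_{ik}a_{jl}\Gamma^0_{ijkl}.
\end{align*}
The coefficient $\Aa_1$ is a fixed linear combination of terms $\tr HW$ with $W$
as in Lemma \ref{lem:words}(2). So it obeys the bounds in (\ref{eq:D1}).

For the first term of $\Aa_2$ we use
\[
\sum\Gamma_{ijij}=2\sum\tr(pX_ipX_ipX_jpX_j)-2\sum\tr(pX_ipX_jpX_ipX_j).
\]
We replace two factors $p$ by $H$ and apply (\ref{eq:rule2}). The last term of
(\ref{eq:rule2}) contributes $O(\Lambda\lambda)$ by Lemma \ref{lem:words}(2). The
remaining contributions are as follows. Each of the four pairs of adjacent
factors $p$ gives $d\sum_i\la u,X_iu\ra\tr(X_i\rho)$ in either trace, so these
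cancel. The two pairs of opposite factors give $2dN\lambda+2d\lambda$ in the first
trace and $4d\lambda$ in the second. Hence
\begin{equation}\label{eq:gain}
\sum_z\sum\Gamma^2_{ijij}=4d(N-1)\lambda+O(\Lambda\lambda).
\end{equation}
Next, $\sum_j\Gamma^1_{ijkj}$ is a fixed linear combination of terms
$\tr HW_{ik}$, where $W_{ik}$ is a word of length four with free indices $i,k$. By
(\ref{eq:rule1}), (\ref{eq:a}) and Lemma \ref{lem:words}(1), the second term of
$\Aa_2$ sums over $z$ to $O(\sqrt{\Lambda^3\lambda\sigma})$. The third term sums to
$O(\Lambda\sigma+\Lambda\lambda)$ by (\ref{eq:Q}), (\ref{eq:a}) and (\ref{eq:b}).
In a basis in which $a$ is diagonal, the fourth term is
$\sum a_{ii}a_{jj}|[X_i,X_j]|^2$. Its absolute value is at most
$\tr(a^2Q)\le4\Lambda|a|^2$, so it sums to $O(\Lambda\sigma)$.

{\it The term $\Bb$.} Expand the alternating tensor
$\ii\,\tr([pX_i,pX_j]pX_k)$ as $c+sc^1+s^2c^2+\cdots$. Then $\Bb(\xi_s)$ is its
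squared norm with respect to $G^{-1}$, with coefficients
\begin{align*}
\Bb_1&=2\la c,c^1\ra-3\tr(aQ'),\\
\Bb_2&=|c^1|^2+2\la c,c^2\ra-6\sum a_{il}c_{ljk}c^1_{ijk}
+3\tr((a^2-b)Q')+3\sum a_{il}a_{jt}c_{ijk}c_{ltk}.
\end{align*}
Put $W=\sum c_{ijk}X_iX_jX_k$. The term $\la c,c^1\ra$ is a fixed multiple of
$\tr HW$. So $\Bb_1$ also obeys the bounds in (\ref{eq:D1}), and (\ref{eq:D1}) is
proved.

By (\ref{eq:rule1}),
\[
\sum_z|c^1|^2\le C\sum_{i,j,k}|X_iX_jX_ku|^2\le C\Lambda\sigma.
\]
In $\sum_zc^2_{ijk}$ the first line of (\ref{eq:rule2}) produces terms
$\delta_{jk}\la u,X_iu\ra$ and their permutations. These are orthogonal to the
alternating tensor $c$. The second line contributes a fixed multiple of
$\la u,Wu\ra=O(\Lambda\lambda)$ to $\sum_z\la c,c^2\ra$. By (\ref{eq:Q}), the third
term of $\Bb_2$ is $O(\sqrt\Lambda\,|a||c^1|)$ and the fifth is $O(\Lambda|a|^2)$.
The fourth is estimated as for $\Aa_2$. Altogether
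$\sum_z\Bb_2=O(\Lambda\sigma+\Lambda\lambda)$.

Since $\Dd_z''=2(\Aa_2-\Bb_2)$, these estimates and (\ref{eq:gain}) give
(\ref{eq:D2}).
\end{proof}

\begin{remark}\label{rem:need} Let $d=2$, and suppose that $N$ is divisible by
$3$. Let $\xi$ be the sum of $N/3$ copies of $\g_2$ in separate diagonal blocks,
so that $n=2N/3$. Then $\lambda=3/2$, $\sigma=r$ and $\mu=-3/4$, and the formulas
above give $\sum_zU_z''=3-6/n$. This is positive for $n>2$. So comparing
Proposition \ref{prop:hua} with the second variation of the volume alone cannot
exclude such planes as maxima of $h$. The term $8(N-1)\lambda$ in (\ref{eq:D2})
does exclude them.
\end{remark}

\section{The pointwise inequality}\label{sec:ineq}

In this section we determine the maximum of $h$ on planes (Theorem
\ref{thm:main}). We first show that a maximizer of a penalized version of $h$
consists of matrices of size $O(m)$ (Corollary \ref{cor:size}). Then we show that
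the size cannot exceed $m$, using Proposition \ref{prop:drop}.

\begin{theorem}\label{thm:main} There is an absolute constant $m_0$ such that for
$n\ge m\ge m_0$ every plane $\xi\subset\g_n$ satisfies $h(\xi)\le1$. Equality
holds if and only if $\xi$ is standard.
\end{theorem}

In order to prove it, we consider on the Grassmannian of planes in $\g_n$ the
continuous function
\begin{equation}\label{eq:Psi}
\Psi(\xi)=h(\xi)\exp\Big(\min\Big\{\frac2N\Dd(\xi),\,210\,m\Big\}\Big).
\end{equation}
In the rest of this section $m$ is larger than an absolute constant. Note that
$m^2/4\le N\le m^2$.

\subsection{Maximizers of the penalized function}

\begin{lemma}\label{lem:top} If $\xi$ maximizes $\Psi$, then $\|\rho\|\le600\,m$
and $\frac2N\Dd(\xi)<210\,m$.
\end{lemma}

\begin{proof} Let $\kappa\ge1$ be the maximum of $h$ on planes in $\g_n$. Since
$\Psi\ge h$, we have $h(\xi)\ge\kappa e^{-210m}$. Let
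$\rho_1\ge\rho_2\ge\cdots$ be the eigenvalues of $\rho$. Let $P$ be the orthogonal
projection onto the span of $j$ leading eigenvectors in $\F^n$, and put
$g_s=1-P+sP$.

For fixed $A$, the determinant in Definition \ref{def:h} for the matrices
$g_sX_ig_s$ is a polynomial in $s$ of degree at most $2jm$. Indeed, after
multiplying $A$ on the right by a unitary (or orthogonal) matrix, only $j$ columns
of $g_sA$ depend on $s$, and they do so affinely. The total degree of all entries
of a compressed matrix is then at most $2jm$.

For $0\le s\le\frac12$ we have
$|g_sX_ig_s|^2\le|g_sX_i|^2\le1-\frac34|PX_i|^2$. Passing to traceless parts does
not increase these norms and does not change $h$. Hadamard's inequality yields
\[
h(g_sX_1g_s,\dots,g_sX_Ng_s)\le\kappa\exp\big(-\tfrac38(\rho_1+\dots+\rho_j)\big).
\]
We apply the interpolation formula of Lemma \ref{lem:app}(1) inside the
expectation, and obtain
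\[
\kappa e^{-210m}\le h(\xi)\le
\kappa\,(4e)^{2jm}\exp\big(-\tfrac38(\rho_1+\dots+\rho_j)\big).
\]
Hence $\rho_j\le13m+560m/j$, which proves the first assertion. Moreover,
$\rho_j^2\le26m\rho_j+(\rho_j-13m)_+^2$, so $\tr\rho^2\le26mN+O(m^2)$. By
(\ref{eq:Dbound}), $\frac2N\Dd\le208m+O(1)$.
\end{proof}

\begin{proposition}\label{prop:max} If $\xi$ maximizes $\Psi$, then for every unit
vector $u\in\F^n$
\begin{equation}\label{eq:max}
\sigma-r+\lambda\le\frac Cm(\sigma+r).
\end{equation}
\end{proposition}

\begin{proof} Put $\beta=2/N$ and $\Lambda=600m$. By Lemma \ref{lem:top}, for every
$z$ the function $\log h_z-\log U_z+\beta\Dd_z$ has a local maximum at $s=0$. Thus
$(\log h_z)'=(\log U_z)'-\beta\Dd_z'$, and
\[
0\ge\sum_z\frac{h_z''}{h(\xi)}-\sum_z\big((\log h_z)'\big)^2
-\sum_z(\log U_z)''+\beta\sum_z\Dd_z''.
\]
By Propositions \ref{prop:hua} and \ref{prop:second},
\begin{align*}
\sum_z\frac{h_z''}{h(\xi)}&=-2(2-d)(2\lambda-\beta\Dd_u')
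\ge-4\lambda-C\beta\Lambda\lambda,\\
\sum_z\big((\log h_z)'\big)^2&\le4r+C\beta\sqrt{\Lambda^3\lambda r}
+C\beta^2\Lambda^3\lambda.
\end{align*}
Both $\beta\Lambda$ and $\beta^2\Lambda^3$ are $O(1/m)$. Inserting (\ref{eq:U}) and
(\ref{eq:D2}), we get
\[
4\sigma-4r+\Big(8-\frac{16}N\Big)\lambda\le\frac Cm(\sigma+\lambda)
+C\sqrt{\frac{\lambda(\sigma+r)}m}.
\]
For large $m$ the coefficient of $\lambda$ on the left is at least $7$, and the
right side is at most $3\lambda+C(\sigma+r)/m$. This proves (\ref{eq:max}).
\end{proof}

\begin{corollary}\label{cor:size} There are absolute constants $\delta,C_1>0$ with
the following property. If $\xi$ maximizes $\Psi$ and $\rho$ is invertible, then
\begin{equation}\label{eq:reg}
\rho\ge\delta m,\qquad n\le m/\delta,\qquad\Phi(\rho)\le\rho^2+C_1m.
\end{equation}
\end{corollary}

\begin{proof} Let $u$ be an eigenvector for the least eigenvalue of $\rho$. Then
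$r=\lambda^2$, and $\sigma\ge\lambda^2$ because
$\Phi(\rho)\ge\lambda\Phi(1)$. So (\ref{eq:max}) gives
$\lambda\le2C\lambda^2/m$. As $\lambda>0$, the first inequality follows. The second
follows from $\tr\rho=N$. The third follows from (\ref{eq:max}) for arbitrary $u$,
since $\sigma,r\le(600m)^2$.
\end{proof}

\subsection{Lowering the size of the matrices}

For a plane $\xi$ with orthonormal basis $(X_i)$ and a unit vector $v\in\F^n$ put
\[
J(v)=|\pi_vX_1\wedge\dots\wedge\pi_vX_N|.
\]
It is convenient to use the normalizations
\[
\tau=\tfrac1n\tr,\qquad\varphi=\tfrac2{dn}\Phi,\qquad x=\varphi(1),\qquad y=m/n.
\]
By (\ref{eq:Phi}), $0\le\varphi(Y)\le\tau(Y)$ for $Y\ge0$. In particular
$0\le x\le1$.

\begin{lemma}\label{lem:J} Let $K$ be a positive definite matrix over $\F$, and
$S=\tau(K)-\varphi(K)+K/n$. Then $S\ge0$, and
\[
J(v)\le(\det K)^{-d/2}\,\la v,Sv\ra^{dn/2}.
\]
\end{lemma}

\begin{proof} Let $P=1-vv^*$, let $T_{ij}=\la PX_iv,PX_jv\ra$, and let
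$t_i=\la v,X_iv\ra$. The Gram matrix of the $PX_iP$ is $1-T-\bar T-tt^T$, and it
dominates the Gram matrix of the $\pi_vX_i$. Therefore
$J(v)^2\le\det(1-T-\bar T)$. If $d=1$, then $T$ is real. If $d=2$, we apply Lemma
\ref{lem:app}(2). In both cases
\[
J(v)\le\det(1-\tfrac2dT)^{d/2}.
\]
The matrices $T$ and $P\Phi(vv^*)P$ have the same nonzero eigenvalues. So the last
determinant is the determinant of the compression of $M=1-n\varphi(vv^*)\ge0$ to
$v^\perp$. This cofactor equals $\det(M+vv^*)-\det M$, hence it is at most
$\det(M+vv^*)$. Finally, by the inequality of arithmetic and geometric means,
\[
\det K\cdot\det(M+vv^*)\le\tau\big(K(M+vv^*)\big)^n=\la v,Sv\ra^n.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:drop} Fix $\delta,C_1>0$. For every sequence of
planes satisfying (\ref{eq:reg}) with $n>m\to\infty$, we have
$\gamma_n\,\E J(v)\to0$.
\end{proposition}

\begin{proof} In this proof constants may depend on $\delta$ and $C_1$. We have
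\begin{equation}\label{eq:x}
x\ge\delta^2,\qquad\varphi(x)\le x^2+C/m,\qquad
y^2-C/m\le\tau(x)\le y^2.
\end{equation}
It suffices to prove the claim along a subsequence of any given subsequence. So we
may assume that $m/n$ converges. We denote its limit again by $y\in[\delta,1]$.

{\it Case 1: $y=1$.} Let $x_0$ be the least eigenvalue of $x$, with unit
eigenvector $w$, and let $Y=n\varphi(ww^*)$. Then $0\le Y\le1$ and $\tau(Y)=x_0$.
Therefore
\[
x_0^2+C/m\ge\la w,\varphi(x)w\ra=\tau(xY)\ge x_0-\tau(1-x).
\]
Since $\tau(1-x)\to0$ and $x_0\ge\delta^2$, it follows that $x_0\to1$. Lemma
\ref{lem:J} with $K=1$ gives $J(v)\le(1-x_0+1/n)^{dn/2}$. As $\gamma_n\le C^n$ by
Proposition \ref{prop:avg}, the claim follows.

{\it Case 2: $y<1$.} We may assume that the normalized eigenvalue distributions of
$x$ converge to a probability measure $\nu$. Its mean is $y^2$. The matrix
$x^2-\varphi(x)$ has trace zero, because $\varphi$ is self-adjoint, and it is at
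least $-C/m$. Hence
\begin{equation}\label{eq:tracenorm}
\tau\,|x^2-\varphi(x)|\to0,
\end{equation}
where $|\cdot|$ denotes here the absolute value of a Hermitian matrix. Since
$\varphi(x)\le\tau(x)$, this implies $\tau\big((x^2-\tau(x))_+\big)\to0$. So $\nu$
is supported in $[\delta^2,y]$.

We apply Lemma \ref{lem:J} with $K=1+x$. Then
\[
2-S=1-\tau(x)+x+\varphi(x)-K/n\ge\tfrac12(1-y^2)
\]
for large $m$. From $t\le(2-t)^{-1}$ for $0\le t<2$ and Lemma \ref{lem:app}(3) we get
\[
\E J(v)\le(\det K)^{-d/2}\,\E\la v,(2-S)v\ra^{-dn/2}
=\big(\det K\cdot\det(2-S)\big)^{-d/2}.
\]
On matrices bounded below by $\frac12(1-y^2)$ the function $\log\det$ is Lipschitz
for the trace norm. So by (\ref{eq:tracenorm}) we may replace $2-S$ by
$1-y^2+x+x^2$, with an error $o(n)$ in the logarithm. Together with Proposition
\ref{prop:avg} this gives
\begin{equation}\label{eq:rate}
\limsup\frac2{dn}\log\big(\gamma_n\E J(v)\big)\le I(y)-\int\chi\,d\nu,
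\end{equation}
where
\[
\chi(t)=\log(1+t)+\log q(t),\qquad q(t)=1-y^2+t+t^2.
\]
We have $2q\,q'^2-q'^4\le q^2$, so $(\log q)''\le1/q'^2$. Hence for $t>0$
\[
\chi''(t)\le\frac1{(1+2t)^2}-\frac1{(1+t)^2}<0.
\]
Thus $\chi$ lies strictly above its chord on $(0,y)$. The measure $\nu$ gives
positive mass to $(0,y)$, because it is supported in $[\delta^2,y]$ and its mean is
$y^2<y$. Consequently
\[
\int\chi\,d\nu>(1-y)\chi(0)+y\chi(y)=(1-y)\log(1-y^2)+2y\log(1+y)=I(y).
\]
So the right side of (\ref{eq:rate}) is negative, and the claim follows.
\end{proof}

\begin{lemma}\label{lem:lip} If $J(v)\ne0$, then
$|\Dd(\xi)-\Dd(\pi_v\xi)|\le48n^2$.
\end{lemma}

\begin{proof} For every subspace of $\g_n$ we have $\|\rho\|\le n$ by
(\ref{eq:Phi}). By (\ref{eq:Q}), deleting one vector of an orthonormal basis
decreases $\Aa$ by at most $8n$ and $\Bb$ by at most $12n$. So it changes $\Dd$ by
at most $12n$. The subspace $\xi\cap\g(v^\perp)$ has codimension less than $2n$
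both in $\xi$ and in $\pi_v\xi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\xi$ maximize $\Psi$ on planes in $\g_n$. Then $\xi\subset\g(V)$ for
$V=(\ker\rho)^\perp$. Neither $h$ nor $\Dd$ depends on the ambient dimension, so
$\xi$ also maximizes $\Psi$ on planes in $\g(V)$. Replacing $n$ by $\dim V\ge m$, we
may assume that $\rho$ is invertible. Then (\ref{eq:reg}) holds.

Suppose that $n>m$. If $J(v)\ne0$, then $\Psi(\pi_v\xi)\le\Psi(\xi)$. By Lemma
\ref{lem:lip} and $n\le m/\delta$, this implies
\[
h(\pi_v\xi)\le e^{96n^2/N}h(\xi)\le C\,h(\xi).
\]
Proposition \ref{prop:avg} now gives
\[
0<h(\xi)\le C\,h(\xi)\,\gamma_n\E J(v).
\]
By Proposition \ref{prop:drop} this is impossible once $m$ exceeds an absolute
constant $m_0$.

Hence $n=m$, which means that every maximizer of $\Psi$ is standard. By
(\ref{eq:norm}) the maximum of $\Psi$ equals $1$, and so $h\le\Psi\le1$. A plane
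with $h=1$ maximizes $\Psi$, and is therefore standard.
\end{proof}

\section{Volume minimizing cycles}\label{sec:cycles}

In this section we deduce that $G_m$ minimizes volume (Theorem \ref{thm:min}) and
classify the minimizers (Theorem \ref{thm:unique}). We assume $n>m\ge m_0\ge4$. The
bi-invariant metric on $G_n$ is then unique up to scale. We normalize it so that
multiplication by $\ii$ identifies $\g_n$ isometrically with the Lie algebra, and
we identify all tangent spaces with $\g_n$ by left translation.

A {\it cycle} is an integral current without boundary, or a rectifiable cycle
modulo $2$, and its volume is its mass. In both settings every homology class
contains a cycle of least volume \cite{Federer1969}. We use the following
regularity theorem: {\it the support of an $N$-dimensional minimizing cycle is a
smooth submanifold outside a closed set of Hausdorff dimension at most $N-2$.} It
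is due to Almgren for integral currents \cite{Almgren2000}, \cite{DS2016}, and to
Federer modulo $2$ \cite{Federer1970}.

\subsection{Minimality}

\begin{theorem}\label{thm:min} Let $n>m\ge m_0$.
\begin{enumerate}
\item $SU(m)\subset SU(n)$ is calibrated by the bi-invariant form $\om$ of Lemma
\ref{lem:prod}.
\item If $m$ is odd, then $SO(m)\subset SO(n)$ is calibrated by a bi-invariant form.
\item $SO(m)$ has least volume in its class in $H_N(SO(n),\Z_2)$, and hence also in
its integral homology class.
\end{enumerate}
\end{theorem}

\begin{proof} Bi-invariant forms are closed. So (1) follows from Theorem
\ref{thm:main} and (\ref{eq:norm}). For (2) we omit the absolute value in the
definition of $h$. This gives an invariant form whose absolute value is at most
$h$. It equals $\pm1$ on an orthonormal basis of $\g_m$, because
$(\det g)^{m-1}\ge0$.

For (3) we use the intersection method of L\^e \cite[\S2]{Le1993}. Let $G'$ be the
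component of $O(n)$ on which $\det=(-1)^{n-m}$. Consider the closed manifold
\[
\Sigma=\{(z,V):\ z\in O(n),\ \dim V=m,\ z|_V=1,\ -z|_{V^\perp}\in SO(V^\perp)\}
\]
of dimension $\dim G_n-N$, and the map
\[
\Theta:G_n\times\Sigma\to G',\qquad\Theta(g,z,V)=zg^{-1}.
\]
The pairs with $\ker(z-1)=V$ form an open subset $\Sigma^\circ$ of full measure,
which embeds in $G'$. Its tangent space at $z$ is $\g(V)^\perp$. Indeed, variations
of $z|_{V^\perp}$ give $\g(V^\perp)$, and conjugation gives all off-diagonal blocks
since $z-1$ is invertible on $V^\perp$.

We claim that almost every $q\in G'$ has exactly one preimage in $G_m\times\Sigma$.
Let $P_1,P_2$ be the projections of $\R^n$ onto the first $m$ and the last $n-m$
coordinates. For almost every $q$ the matrix $1-P_2q^{-1}P_2$ is invertible, since
this analytic condition holds for $q=P_1-P_2\in G'$. Then
\[
V_q=\{w:\ P_2w=P_2q^{-1}w\}
\]
is a graph over $\R^m$. For $g\in O(m)$ the fixed space of $qg$ lies in $V_q$. It
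equals $V_q$ if and only if $gP_1w=P_1q^{-1}w$ for all $w\in V_q$. Both $P_1w$ and
$P_1q^{-1}w$ have the same length, so this determines a unique $g\in O(m)$. An
orthogonal matrix with $m$-dimensional fixed space has determinant $(-1)^{n-m}$.
Hence $\det g=1$ and $(qg,V_q)\in\Sigma^\circ$, which proves the claim.

It follows that $\Theta_*([G_m]\times[\Sigma])=[G']$ modulo $2$. Let $T$ be a
minimizing cycle in the class $[G_m]$. Then $\Theta$ maps $\spt T\times\Sigma$ onto
$G'$. Let $M$ be the regular part of $\spt T$. By the regularity theorem, the image
of $M\times\Sigma^\circ$ has full measure.

The Jacobian of $\Theta|_{M\times\Sigma^\circ}$ at $(g,z,V)$ is the absolute
determinant of the orthogonal projection $T_gM\to\g(V)$. The volume of
$\Sigma^\circ$ induces a finite invariant measure on the Grassmannian of the spaces
$V$. As in the proof of Proposition \ref{prop:avg}, the integral of the Jacobian
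over $\Sigma^\circ$ is therefore $c\,h(T_gM)$, with a constant $c=c(m,n)>0$. The area
formula gives
\[
\vol(G')\le c\int_Mh(T_gM)\,d\!\vol.
\]
By the claim, equality holds for $M=G_m$, that is, $\vol(G')=c\vol(G_m)$. Using
Theorem \ref{thm:main} we conclude that
\begin{equation}\label{eq:crofton}
\vol(G_m)\le\int_Mh(T_gM)\,d\!\vol\le\vol(T).
\end{equation}
The statement on integral classes follows, as reduction modulo $2$ does not
increase volume.
\end{proof}

\subsection{Uniqueness}

\begin{lemma}\label{lem:coset} Let $M\subset G_n$ be a connected submanifold all of
whose tangent planes are standard. Then $M$ is an open subset of a translate
$g_1G_mg_2$.
\end{lemma}

\begin{proof} Write $T_gM=\g(V_g)$, and let $\Pi(g)$ be the orthogonal projection
onto $V_g$. The Maurer--Cartan form $\vartheta=g^{-1}dg$ satisfies
$(1-\Pi)\vartheta=0$ on $M$. Differentiating, and using
$d\vartheta=-\vartheta\wedge\vartheta$, we get $d\Pi\wedge\vartheta=0$. This means
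\[
d\Pi(X)\,Y=d\Pi(Y)\,X\quad\text{for all }X,Y\in\g(V_g).
\]
Let $X$ have rank two, and choose $0\ne w\in V_g\cap\ker X$. Then $d\Pi(X)Yw=0$ for
all $Y$. As $m\ge4$, the vectors $Yw$ obtained in this way span $V_g$ over $\C$.
Hence $d\Pi(X)\Pi=0$. Taking adjoints and differentiating $\Pi^2=\Pi$ gives
$d\Pi(X)=0$. Matrices of rank two span $\g(V_g)$, so $V_g$ is constant. Thus $M$ is
open in a left coset of a conjugate of $G_m$.
\end{proof}

\begin{theorem}\label{thm:unique} Let $n>m\ge m_0$, and let $T$ be a cycle with
$\vol(T)=\vol(G_m)$. Suppose that $T$ is homologous to $G_m$ over $\R$ in cases (1)
and (2) of Theorem \ref{thm:min}, or over $\Z_2$ in case (3). Then $T$ is a
translate $g_1G_mg_2$ with multiplicity one.
\end{theorem}

\begin{proof} The cycle $T$ is minimizing. By the calibration inequality, or by
(\ref{eq:crofton}), we have $h=1$ on the tangent planes of the regular part $M$ of
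$\spt T$. These planes are standard by Theorem \ref{thm:main}. By Lemma
\ref{lem:coset}, a component of $M$ is open in a translate $L$ of $G_m$.

The singular set of $T$ has dimension at most $N-2$, so its complement $L'$ in $L$
is connected. The points of $L'$ near which $\spt T$ coincides with $L$ form a
nonempty open subset. This subset is also closed in $L'$. Indeed, near a limit point
$\spt T$ is open in a translate of $G_m$, and two translates with a common open
subset are equal. Hence $L\subset\spt T$. Since $\vol(T)=\vol(L)$, the cycle $T$ is
$L$ with multiplicity one.
\end{proof}

\section{Examples}\label{sec:ex}

In this section we record one further family of calibrated subgroups, and two
examples with small $m$.

\begin{enumerate}
\item For odd $m\ge m_0$ and $n>m$, the subgroup $Spin(m)\subset Spin(n)$ is
calibrated by the pull-back of the form in Theorem \ref{thm:min}(2).

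\item Theorem \ref{thm:main} fails for $d=1$ and $m=2$. Let $X$ be the unit vector
of $\g_{2l}$ which is proportional to the standard complex structure. As
$l\to\infty$, the off-diagonal entry of $A^*XA$ converges to $\ii$ times a standard
Gaussian variable, by the central limit theorem. Since $Z_2=1$, we get
$h(X)\to2/\sqrt\pi>1$.

\item Theorem \ref{thm:min}(2) fails for $m=3$ and $n\ge5$. The subgroup
$Spin(3)\subset Spin(n)$ has Dynkin index $2$. So $SO(3)$ is homologous over $\R$
to $SU(2)\subset SO(4)\subset SO(n)$, suitably oriented, while
$\vol SO(3)=\sqrt2\,\vol SU(2)$.
\end{enumerate}

\begin{remark} We know of no such example in the unitary series. By
\cite{Tasaki1985}, the subgroup $SU(2)$ is calibrated. Theorem \ref{thm:min} thus
leaves the unitary problem open only for $3\le m<m_0$.
\end{remark}

\section{Appendix. Three elementary facts}

In this Appendix we prove the facts on polynomials and determinants used in
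Section \ref{sec:ineq}.

\begin{lemma}\label{lem:app}
\begin{enumerate}
\item For $D\ge1$ there are $s_0,\dots,s_D\in[0,\frac12]$ and real numbers $w_l$
with $\sum|w_l|\le(4e)^D$, such that $q(1)=\sum w_lq(s_l)$ for all polynomials $q$
of degree at most $D$.
\item If $T_1,T_2\ge0$ and $T_1+T_2\le1$, then
$\det(1-T_1-T_2)\le\det(1-T_1)\det(1-T_2)$.
\item If $S$ is a positive definite $n\times n$ matrix over $\F$, and $v$ is uniform
on the unit sphere, then $\E\la v,Sv\ra^{-dn/2}=(\det S)^{-d/2}$.
\end{enumerate}
\end{lemma}

\begin{proof} For (1) use Lagrange interpolation at $s_l=l/(2D)$. Then
$|w_l|\le(2D)^D/(l!\,(D-l)!)$, and the sum of these bounds is
$(4D)^D/D!\le(4e)^D$.

For (2) we may assume $T_1<1$ by continuity. Then
\[
\frac{\det(1-T_1-T_2)}{\det(1-T_1)}
=\det\big(1-T_2^{1/2}(1-T_1)^{-1}T_2^{1/2}\big)\le\det(1-T_2).
\]

For (3) compute the volume of the ellipsoid $\{w\in\F^n:\la w,Sw\ra\le1\}$ in polar
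coordinates.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Almgren2000}{\sc F. J. Almgren}, Almgren's big regularity paper, World
Scientific, 2000.
\bibitem{BL2020}{\sc P. B\"urgisser and A. Lerario}, Probabilistic Schubert
calculus, J. Reine Angew. Math. 760 (2020), 1--58.
\bibitem{Thi1978}{\sc Dao Trong Thi}, Minimal surfaces in compact Lie groups,
Russian Math. Surveys 33:3 (1978), 145--146.
\bibitem{DS2016}{\sc C. De Lellis and E. Spadaro}, Regularity of area minimizing
currents III: blow-up, Ann. of Math. 183 (2016), 577--617.
\bibitem{Federer1969}{\sc H. Federer}, Geometric measure theory, Springer, 1969.
\bibitem{Federer1970}{\sc H. Federer}, The singular sets of area minimizing
rectifiable currents with codimension one and of area minimizing flat chains modulo
two with arbitrary codimension, Bull. Amer. Math. Soc. 76 (1970), 767--771.
\bibitem{GMZ1989}{\sc H. Gluck, F. Morgan and W. Ziller}, Calibrated geometries in
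Grassmann manifolds, Comment. Math. Helv. 64 (1989), 256--268.
\bibitem{HL1982}{\sc R. Harvey and H. B. Lawson}, Calibrated geometries, Acta Math.
148 (1982), 47--157.
\bibitem{Hitchin2022}{\sc N. Hitchin}, A remark on calibrations and Lie groups,
arXiv:2201.06331.
\bibitem{Hua1963}{\sc L. K. Hua}, Harmonic analysis of functions of several complex
variables in the classical domains, Amer. Math. Soc., 1963.
\bibitem{LS1973}{\sc H. B. Lawson and J. Simons}, On stable currents and their
application to global problems in real and complex geometry, Ann. of Math. 98
(1973), 427--450.
\bibitem{Le1990}{\sc H. V. L\^e}, Relative calibration and the problem of stability
of minimal surfaces, Lect. Notes in Math. 1453, Springer, 1990, 245--262.
\bibitem{Le1993}{\sc H. V. L\^e}, Application of integral geometry to minimal
surfaces, Internat. J. Math. 4 (1993), 89--111; corrected version, arXiv:1401.5227.
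\bibitem{Liu1995}{\sc X. Liu}, Volume minimizing cycles in compact Lie groups, Amer.
J. Math. 117 (1995), 1203--1248.
\bibitem{MT1990}{\sc K. Mashimo and H. Tasaki}, Stability of closed Lie subgroups in
compact Lie groups, Kodai Math. J. 13 (1990), 181--203.
\bibitem{OT1986}{\sc Y. Ohnita and H. Tasaki}, Uniqueness of certain 3-dimensional
homologically volume minimizing submanifolds in compact simple Lie groups, Tsukuba
J. Math. 10 (1986), 11--16.
\bibitem{Robles2012}{\sc C. Robles}, Parallel calibrations and minimal submanifolds,
Illinois J. Math. 56 (2012), 383--395.
\bibitem{Tasaki1985}{\sc H. Tasaki}, Certain minimal or homologically volume
minimizing submanifolds in compact symmetric spaces, Tsukuba J. Math. 9 (1985),
117--131.
\end{thebibliography}

\end{document}
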